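\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\BA}{\mathbb A}
\newcommand{\BF}{\mathbb F}
\newcommand{\BL}{\mathbb L}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BX}{\mathbb X}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CF}{\mathcal F}
\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\Ob}{\breve{\mathcal O}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Spf}{\mathrm{Spf}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
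\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On an Arithmetic Fundamental Lemma in arbitrary signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The fixed point locus of a regular elliptic element on the unitary Rapoport--Zink space of signature $(r,n-r)$ is a virtual curve. We show that its local Faltings height, summed over a stable conjugacy class, is $-2\binom{n-2}{r-1}$ times the derivative of an orbital integral on $GL_n$. We prove this for all $n$ and $r$ over local function fields of odd characteristic, and over $p$-adic fields, $p$ odd, whose ramification index is large in terms of $n$, the residue field and the discriminant of the element.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We begin by formulating an identity of arithmetic fundamental lemma type which makes sense in every signature. We then state the cases in which we prove it and compare it with earlier work.

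The arithmetic fundamental lemma (AFL) of W.~Zhang \cite{Z1} takes place on the unitary Rapoport--Zink space of signature $(1,n-1)$. Its geometric side is the intersection of a special divisor with the fixed point locus of an element of the unitary group \cite[Prop.~4.2]{RTZ}. Rapoport, Terstiege and Zhang \cite{RTZ} proved it for minuscule elements (for $F=\BQ_p$ and $n\le 2p-2$), and it is now known in general \cite{Z2,MZ,ZZ}. In signature $(r,n-r)$ the special cycles have codimension $r$, and this intersection problem disappears. But the fixed point locus still has virtual dimension one, so it can be intersected with the Hodge bundle. This is the problem we study.

Let $p$ be an odd prime. Let $F$ be a non-archimedean local field, of characteristic $0$ or $p$, whose residue field $k$ has $q$ elements and characteristic $p$. Let $\CO$ be its ring of integers, $\pi$ a uniformizer, and $v$ the valuation with $v(\pi)=1$. Let $E/F$ be the unramified quadratic extension and $\eta$ its character. Fix $0<r<n$ and put
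$$\beta=\binom{n-2}{r-1}.$$

Let $P\in\CO[T]$ be monic of degree $n$ with non-zero discriminant. Put $R=\CO[T]/(P)$ and $K=R\otimes F=\prod K_i$. Let $f_i$ be the residue degree of the field $K_i$ over $F$, and let $\delta$ be the length of the $\CO$-module $\CO_K/R$. By \cite[Thm.~2.5]{Y2}, the series
$$L_R(u)=\prod_i(1-u^{f_i})\cdot\sum_{I\subset R}u^{\ell(R/I)}$$
is a polynomial of degree $2\delta$. Here $I$ runs through the ideals of finite index, and $\ell$ is the length over $\CO$. We put
\begin{equation}\label{orb}
O(P,s)=q^{\delta s}L_R(-q^{-s}).
\end{equation}
This is a normalized orbital integral. Indeed, identify $R$ with $\CO^n$, so that $T$ becomes a matrix $\gamma_P$ and $1$ a vector $u_0$. Duality matches ideals of $R$ with $R$-lattices containing $R$, hence
$$O(P,s)=q^{\delta s}\prod_i\big(1-(-q^{-s})^{f_i}\big)\int_{GL_n(F)}1_{M_n(\CO)}(h^{-1}\gamma_Ph)\,1_{\CO^n}(h^{-1}u_0)\,\eta(\det h)|\det h|^{-s}dh,$$
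where $GL_n(\CO)$ has volume one.

Let $\CN$ be the unitary Rapoport--Zink space of signature $(r,n-r)$, with Hodge bundle $\omega$. It is acted on by the unitary group of a hermitian space $V$ of dimension $n$. Let $\Sigma(P)$ be the set of $U(V)$-conjugacy classes of self-adjoint $\gamma\in\End_E(V)$ with characteristic polynomial $P$. We call $P$ \emph{elliptic} if all $f_i$ are odd, so that the centralizers of these $\gamma$ are compact. For $\gamma\in\Sigma(P)$ let $Z(\gamma)\subset\CN$ be the locus where $\gamma$ lifts to an endomorphism. It is the fixed point locus of the Cayley transform of $\gamma$. Under a finiteness condition (F) on $Z(\gamma)$ we define in \S\ref{intersection}
$$\Int(\gamma)=\log q\cdot\Big(\sum_x h(X_x)+\deg\big(c_1(\omega)\cap[Z(\gamma)]^{\rm v}\big)\Big).$$
Here $x$ runs through the geometric points of the generic fiber of $Z(\gamma)$, whose number we denote by $\deg Z(\gamma)$. The number $h(X_x)$ is the local difference of Faltings heights between $X_x$ and an isogenous module on which $\CO_K$ acts. The class $[Z(\gamma)]^{\rm v}$ is the vertical part of the virtual fundamental class.

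\begin{conjecture}\label{AFL}
Let $P$ be elliptic. Then every $\gamma\in\Sigma(P)$ satisfies {\rm (F)}, and
$$\sum_{\gamma\in\Sigma(P)}\deg Z(\gamma)=\binom nr O(P,0),\qquad
\sum_{\gamma\in\Sigma(P)}\Int(\gamma)=-2\binom{n-2}{r-1}O'(P,0).$$
\end{conjecture}

Our result is the following.

\begin{theorem}\label{main}
Let $n$ and $r$ be arbitrary.

\smallskip
\noindent (i) Conjecture \ref{AFL} holds if $F$ has characteristic $p$.

\smallskip
\noindent (ii) For every $\Delta$ there is an integer $e_0=e_0(q,n,\Delta)$ such that Conjecture \ref{AFL} holds whenever $F$ is $p$-adic of ramification index at least $e_0$ and $v({\rm disc}\,P)\le\Delta$.
\end{theorem}

Assertion (i) is proved in \S\ref{proof1} and assertion (ii) in \S\ref{proof2}. For given $q$, $n$ and $\Delta$, the theorem covers all local fields but finitely many. We do not prove the conjecture for the remaining ones, and in particular not for $F=\BQ_p$. Our proof gives no value for $e_0$.

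There is no hypothesis of minuscule type in the theorem, and no restriction on the dimension of the special fiber of $Z(\gamma)$. The proof uses no description of $\CN_{\rm red}$, and it does not compute the horizontal and vertical terms separately.

The identity belongs to an arithmetic Lefschetz trace formula. The virtual curve $Z(\gamma)$ is the local form of the derived CM cycle of \cite{Z2}. Chen, Lu and Zhang \cite{CLZ} conjecture that in signature $(1,n-1)$ the arithmetic intersection of the diagonal of a Shimura variety, a Hecke correspondence and the Hodge bundle is governed by derivatives of adjoint $L$-functions. They propose a relative trace formula approach and treat $n=2$. Their work is in progress, and we claim no priority for $r=1$. For $n=2$, Conjecture \ref{AFL} is a statement about quasi-canonical liftings, comp.\ \cite{NT}. Z.~Wang \cite{W} proves a spectral formula of this kind for global shtukas of split groups, using geometric Langlands theory. He predicts that for Shimura varieties the Dynkin index appears as a factor, which in our case is $\beta$. Theorem \ref{main} exhibits this factor for each stable orbit, and also in mixed characteristic. We know of no earlier identity between intersection numbers and derivatives of orbital integrals on unitary Rapoport--Zink spaces of general signature. The splitting of a local height into a change of Faltings height and a vertical degree is modeled on R.~Chen's work on special cycles \cite{C}.

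The proof of (i) follows the method of Yun \cite{Y1} and Yun--Zhang \cite{YZ}. We realize $R$ as the only singularity of a spectral curve. The Hecke correspondence of type $r$, capped with $c_1(\omega)$, acts on the $i$-th perverse graded piece of the cohomology of the compactified Jacobian by a scalar which is linear in $i$ with slope $2\beta$. This produces the derivative. The local term is then isolated by a comparison with the normalized curve. The proof of (ii) uses close local fields in the sense of Krasner and Deligne \cite{D}. Bartling and Ito \cite{BI} use close fields to transfer fundamental lemmas, and remark that their method applies to the AFL. Our argument is based instead on a description of bounded parts of $\CN$ by Lagrangian subgroup schemes.

The paper is arranged as follows. Sections 2 and 3 define the moduli space and the intersection number. Section 4 constructs a family of spectral curves, section 5 computes a global intersection number, and section 6 deduces (i). Section 7 compares the spaces $\CN$ for close fields, and section 8 deduces (ii).

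Besides the case of $\BQ_p$, two questions remain open. What is $\Int(\gamma)$ for a single class when $\Sigma(P)$ has several elements? (If $P$ is irreducible, there is only one.) And does the identity hold for non-elliptic $P$, where non-basic isogeny classes contribute as well?

\medskip
\noindent{\bf Notation.} We write $\BF$ for an algebraic closure of $k$, $\breve F$ for the completed maximal unramified extension of $F$, $\Ob$ for its ring of integers, and $\sigma$ for the Frobenius. We put $\breve K=K\otimes_F\breve F$ and $\Ob_K=\CO_K\otimes\Ob$. The $q$-Frobenius of a $k$-scheme is $\Fr$. Chow groups and Segre classes are those of \cite{Fu}.

\section{The set up}

Formal $\CO$-modules are always strict. An isogeny of degree $q^h$ has height $h$. Let $\BL$ be the Lubin--Tate module with $[\pi](x)=\pi x+x^q$, and let $X^\vee$ be the Faltings dual of $X$ with respect to $\BL$ \cite{Fa}. There are $\CO$-bilinear Weil pairings
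$$X[\pi^m]\times X^\vee[\pi^m]\to\BL[\pi^m].$$
A homomorphism and its dual are adjoint for these pairings, and the annihilator of $X[\pi^m]$ in $X^\vee[\pi^m]$ is trivial.

Let $Y$ be the Lubin--Tate $\CO_E$-module over $\Ob$ with $[\pi](x)=\pi x+x^{q^2}$, equipped with a principal polarization. Let $\overline Y$ be $Y$ with the conjugate action, and put $\BX=Y^r\times\overline Y^{\,n-r}$. The functor $\CN$ assigns to an $\Ob$-scheme $S$ on which $\pi$ is locally nilpotent the set of quadruples $(X,\iota,\lambda,\rho)$. Here $X$ is a formal $\CO$-module of height $2n$, $\iota$ is an $\CO_E$-action of signature $(r,n-r)$, $\lambda$ is a principal polarization, and $\rho:X\to\BX_S$ is a quasi-isogeny respecting actions and polarizations. By rigidity it suffices to give $\rho$ modulo $\pi$. This functor is a formal scheme, locally formally of finite type and formally smooth of relative dimension $d=r(n-r)$ over $\Spf\,\Ob$. For $p$-adic $F$ see \cite[Prop.~1.2]{M}; for the other case see below. We put $\omega=\det(\Lie X)^\vee$, and write $T_\CN$ for the relative tangent bundle.

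Let $V=\Hom_{\CO_E}(\overline Y_\BF,\BX_\BF)\otimes F$. This is a hermitian space whose discriminant has valuation $\equiv r \bmod 2$, and $\End^0_E(\BX_\BF)=\End_E(V)$. The form extends to $\breve V=V\otimes_E\breve F$, linearly in the first and $\sigma$-linearly in the second variable. For a lattice $M$ put $M^*=\{x\mid(x,M)\subset\Ob\}$. By Dieudonn\'e theory, $\CN(\BF)$ is the set of lattices $M\subset\breve V$ with $\pi M\subset M^*\subset M$ and $\dim M/M^*=r$.

If $F=k((t))$ and $\pi=t$, this description holds in families. Let $\zeta$ be the image of $t$ in $\CO_S$, and put $\xi=t-\zeta$. The coordinate module $M(X)=\varprojlim\Hom_k(X[t^m],\mathbb G_a)$ gives an anti-equivalence with local shtukas over $\CO_S[[t]]$ whose Frobenius is topologically nilpotent and has cokernel killed by $\xi$ \cite{HS}. This cokernel is $(\Lie X)^\vee$, and $M(X^\vee)=\Hom(M(X),M(\BL))$. The $\CO_E$-action and the polarization give $M(X)=M\oplus M^\vee$. Hence $\CN(S)$ is the set of $\CO_S[[t]]$-lattices $M\subset V\otimes_E\CO_S((t))$ such that
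\begin{equation}\label{lattices}
\xi M\subset M^*\subset M,\qquad M/M^*\text{ is locally free of rank }r\text{ over }\CO_S.
\end{equation}
(Contravariance replaces $V$ by its dual, which is isometric to $V$. This at most permutes $\Sigma(P)$.) In these terms
\begin{equation}\label{colie}
(\Lie X)^\vee=M/M^*\oplus(M^*/\xi M)^\vee.
\end{equation}
Representability is a case of \cite[Thm.~4.18]{AH}. Along a square-zero thickening $M^*$ lifts canonically, because it depends only on $\sigma^*M$. The lifts of $M$ are then the lifts of the subbundle $M/M^*\subset\xi^{-1}M^*/M^*$, which proves formal smoothness.

We return to arbitrary $F$. From now on $P$ is elliptic. By a \emph{$K$-form} we mean a free $\breve K$-module of rank one with a non-degenerate sesquilinear $\breve F$-valued form for which $K$ acts self-adjointly.

\begin{lemma}\label{forms}
(i) Every $K$-form comes from a hermitian $E$-space with a self-adjoint endomorphism of characteristic polynomial $P$. This pair is unique up to isomorphism, and it is determined by the parities of the valuations of the discriminants of its $K_i$-components.

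\noindent (ii) The automorphisms of a $K$-form lie in $\Ob_K^\times$.

\noindent (iii) A $K$-form with an $\Ob_K$-lattice $L$ is determined up to isomorphism by the position of $L^*$ relative to $L$.
\end{lemma}

\begin{proof}
On a generator the form is ${\rm tr}(\theta x\sigma(y))$ with $\theta\in\breve K^\times$. A change of generator multiplies $\theta$ by $z\sigma(z)$. By Lang's theorem every unit has this shape with $z$ a unit, which gives (iii). The valuations of $K_i\otimes\breve F$ form the group $\BZ^{f_i}$, on which $\sigma$ acts by a cyclic shift. As $f_i$ is odd, $1+\sigma$ is injective on it, and the cokernel is $\BZ/2$, generated by a uniformizer of $K_i$. This gives (ii). It also gives (i), because hermitian $K_i\otimes E$-lines are classified by the same group $\BZ/2$, and ${\rm Nm}_{K_i/F}$ preserves the parity of valuations.
\end{proof}

\begin{lemma}\label{bounded}
Let $\gamma\in\Sigma(P)$ with $\pi^c\gamma\in\End(\BX_\BF)$. There is an integer $a$, depending only on $n$, $\delta$ and $c$, such that $\pi^a\rho^{-1}$ is an isogeny at every $\BF$-point of $Z(\gamma)$.
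\end{lemma}

\begin{proof}
Call two lattices close if each is contained in $\pi^{-j}$ times the other, for some $j$ bounded in terms of $n,\delta,c$. Since $\pi^\delta\CO_K\subset R$, the lattice $M_0$ of $\BX_\BF$ is close to $L=\CO_KM_0$, and a $\gamma$-stable $M\in\CN(\BF)$ is close to $\CO_KM=zL$. Hence $L$ is close to $L^*$, and $zL$ is close to $(zL)^*=\sigma(z)^{-1}L^*$. So the valuations of $z\sigma(z)$ are bounded. By the injectivity of $1+\sigma$, so are those of $z$. Thus $M$ is close to $M_0$.
\end{proof}

\section{An intersection problem}\label{intersection}

Let $\gamma\in\Sigma(P)$ and $Z=Z(\gamma)$. Choose $\varepsilon\in\CO_E^\times$ with $\bar\varepsilon=-\varepsilon$. As the $f_i$ are odd, $\gamma\pm\varepsilon$ are units in $\CO_E[\gamma]$. So $g=(\gamma-\varepsilon)/(\gamma+\varepsilon)$ is unitary and $\CO_E[g]=\CO_E[\gamma]$. Hence $Z$ is the intersection of the diagonal $\Delta_\CN$ with the graph $\Gamma_g$. In particular, it is locally defined in $\CN$ by $d$ equations.

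Let $Z^{\rm h}\subset Z$ be defined by the ideal of $\pi$-power torsion. The finiteness condition is the following.
\begin{itemize}
\item[(F)] $Z$ is $\pi$-adic and proper over $\Spf\,\Ob$, and $Z^{\rm h}=\Spf\,A$ for a finite flat, generically \'etale $\Ob$-algebra $A$.
\end{itemize}
We assume it in this section.

A geometric point $x$ of $A[1/\pi]$ gives a formal module $X=X_x$ with $R$-action, over the ring of integers of a finite extension of $\breve F$. Let $H\subset X[\pi^\delta]$ be the flat closure of the subgroup of the generic fiber killed by the ideal $\pi^\delta\CO_K$ of $R$. Then $\CO_K$ acts on $X/H$. With $\varphi:X\to X/H$ we put
\begin{equation}\label{height}
h(X)=v(\det\Lie\,\varphi)-\tfrac12{\rm ht}(\varphi).
\end{equation}
Any other $K\otimes E$-linear quasi-isogeny to a module with $\CO_K$-action gives the same value. Indeed, a look at Tate modules shows that it differs from $\varphi$ by an isomorphism and an element $z\in K^\times$. Since the Hodge filtration is Lagrangian, each root of $P$ occurs once as an eigenvalue on $\Lie X$. Hence $v(\det\Lie\,z)=v({\rm Nm}\,z)=\frac12{\rm ht}(z)$.

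The open complement $Z^\circ=Z\setminus Z^{\rm h}$ is a scheme, obtained by removing finitely many points. So $A_i(Z^\circ)=A_i(Z_{\rm red})$ for $i\ge1$.

\begin{definition}
The vertical class of $Z$ is the component of dimension one
$$[Z]^{\rm v}=\{c(T_\CN)\cap s(Z^\circ,\CN)\}_1\in A_1(Z_{\rm red}),$$
where $s(Z^\circ,\CN)$ is the Segre class of the normal cone.
\end{definition}

This is the refined intersection product $\Delta_\CN\cdot\Gamma_g$ over $Z^\circ$, cf.\ \cite[Prop.~6.1]{Fu}. The number $\Int(\gamma)$ is now defined. Note that both sides of Conjecture \ref{AFL} depend only on the ring $R$, not on its generator $T$.

\begin{lemma}\label{ambient}
The class $c(T_\CN)\cap s(Z^\circ,\CN)$ is the same for all embeddings of $Z^\circ$ into formal schemes which are formally smooth and locally formally of finite type over $\Ob$.
\end{lemma}

\begin{proof}
We follow \cite[Ex.~4.2.6]{Fu}. Given a second embedding into $\CN_1$, embed $Z^\circ$ diagonally into $\CN\times\CN_1$. Locally, after completing along $Z^\circ$, the projection to $\CN$ has a section extending the one given over $Z^\circ$. So it is a formal polydisc bundle, with $Z^\circ$ in the zero section. Therefore the normal cone in $\CN\times\CN_1$ is an extension of the normal cone in $\CN$ by $T_{\CN_1}$. By \cite[Ex.~4.1.6]{Fu}, $s(Z^\circ,\CN)=c(T_{\CN_1})\cap s(Z^\circ,\CN\times\CN_1)$. Now use symmetry.
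\end{proof}

\begin{remark}
Let $n=2$, let $K/F$ be a ramified field extension, and let $R=\CO+\pi\CO_K$. Then $\delta=1$ and $L_R=1+qu^2$. The generic fiber of $Z$ consists of two canonical liftings, with $h=0$, and $2q$ quasi-canonical liftings of level one, with $h=(q-1)/q$. There is no vertical class. Both sides of the second identity of Conjecture \ref{AFL} equal $2(q-1)\log q$.
\end{remark}

\section{A family of spectral curves}

In \S\S4--6 we let $F=k((t))$, viewed as the completion of $\BP^1$ at $t=0$. A \emph{spectral curve of degree $D$} is a curve $\pr:C_b\to\BP^1$ in the total space of $\CO(D\infty)$, given by a polynomial $P_b=T^n+b_1T^{n-1}+\dots+b_n$ with $\deg_tb_i\le iD$.

\begin{lemma}\label{global}
For some $D\ge n\delta$ there is a geometrically integral spectral curve $C$ of degree $D>0$ over $k$ with the following properties. Its completion over $t=0$ is $R$, it is smooth elsewhere, and its fiber over $\infty$ is \'etale and contains a rational point $c$.
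\end{lemma}

\begin{proof}
Let $m$ be a large multiple of $p$. By Hensel's lemma, every monic polynomial of degree $n$ congruent to $P$ modulo $t^m$ defines a ring isomorphic to $R$. Call a closed point $y\ne0$ of $\BA^1$ small if $|k(y)|\le n$. Choose a monic $P_0\in k[t][T]$ of degree $n$, congruent to $P$ modulo $t^m$, separable at all small points, and with $P_0(t,0)\neq0$.

If $p\nmid n$, put $j=0$ and $Q=\partial_TP_0$. If $p\mid n$, put $j=1$ and $Q=P_0-T\partial_TP_0$. The leading coefficient of $Q$ in $T$ is a non-zero constant, and $T^j$ vanishes on no component of $\{Q=0\}$. So we can choose $w_0\in k[t]$ such that
$$\Xi=\{Q=\partial_tP_0+t^mw_0'T^j=0\}$$
is finite. For any $w\in k[t]$, the affine singular points of the curve defined by
$$P_0+t^m(w_0+w^p)T^j$$
lie in $\Xi$. A given point of $\Xi$ over $y\ne0$ is singular for at most one value of $w(y)$. If $y$ is not small, we prescribe $w(y)$ so as to avoid these at most $n$ values. If $y$ is small, we require $w_0(y)+w(y)^p=0$. These are finitely many conditions. For $D$ a large multiple of $p$ they can be met by a $w$ of degree $((n-j)D-m)/p$ with leading coefficient $-1$. The fiber over $\infty$ is then $T^n-T^j=0$, which is \'etale and contains the point $T=1$.

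Suppose the polynomial had a non-trivial factorization over $\BF$. The resultant of the factors would have degree at least $D$ and vanish only at $t=0$. Its square divides the discriminant, whose order at $0$ is fixed. This is impossible for large $D$.
\end{proof}

Fix such a $C$. Let $g$ be its arithmetic genus. The normalization $\tilde C$ has genus $g-\delta$. Define $L_C(u)$ by
$$\sum_j\#{\rm Hilb}^j(C)(k)\,u^j=\frac{L_C(u)}{(1-u)(1-qu)},$$
and likewise $L_{\tilde C}(u)$. Comparing Euler products gives
\begin{equation}\label{euler}
L_C=L_{\tilde C}\cdot L_R.
\end{equation}

Consider the smooth variety of geometrically integral spectral curves of degree $D$ which are \'etale over $\infty$, with a marked point $c$ over $\infty$. Let $B$ be a connected open neighborhood of the point $b_0=(C,c)$. By semicontinuity we may assume that the geometric $\delta$-invariant of $C_b$ is at most $\delta$ on $B$.

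Let $f:J\to B$ be the relative compactified Jacobian. It parametrizes torsion-free sheaves $\CF$ of rank one on $C_b$, trivialized at $c$, such that the vector bundle $M=\pr_*\CF$ has degree $r$. The morphism $f$ is projective. To give $\CF$ is to give $M$ with a Higgs field of characteristic polynomial $P_b$ \cite{BNR}.

\begin{lemma}\label{smooth}
(i) $J$ is smooth, and for each $x\in\BP^1$ the evaluation of the Higgs field at $x$ is a smooth morphism $J\to[\mathfrak{gl}_n/GL_n]$.

\noindent (ii) On the geometric fiber $J_{b_0}$, the Chern classes $c_i(T_J)$, $i>0$, are homogeneous polynomials of degree $i$ in classes of line bundles algebraically equivalent to zero.
\end{lemma}

\begin{proof}
The deformations of a Higgs bundle are governed by the complex $\mathcal E=[\mathcal End\,M\to\mathcal End\,M(D\infty)]$, and those trivial at $x$ by $\mathcal E(-x)$. The groups $H^2(\mathcal E)$ and $H^2(\mathcal E(-x))$ are dual to $\Hom(\CF,\CF\otimes\pr^*\CO(-j))$ with $j=D+2$ and $j=D+1$. They vanish because $C_b$ is integral. This gives (i). It also shows that the $K$-theory class of $T_J$ is $D\,[\mathcal End(M_\infty)]$ up to trivial bundles. On $J_{b_0}$ the bundle $M_\infty$ is the sum of the restrictions of $\CF$ to the points over $\infty$. Since the smooth locus of $C$ is connected, these are algebraically equivalent to the trivial bundle $\CF|_c$.
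\end{proof}

\begin{lemma}\label{severi}
The locus in $B$ where $C_b$ has $\delta$-invariant $\delta_1$ has codimension at least $\delta_1$.
\end{lemma}

\begin{proof}
We work over $\BF$. Let $Q$ be an $\BF[[t]]$-module of length $j>0$ with at most $n$ generators. The ideals $I\subset\BF[[t]][T]$ whose quotient is isomorphic to $Q$ correspond to the free ${\rm Aut}(Q)$-orbits on an open subset of $\End(Q)\times Q$. So they form an irreducible variety of dimension $j$. The quotient by $I$ is generated by $1,\dots,T^{n-1}$. Hence the pairs $(I,G)$, with $G\in I/t^j$ monic of degree $n$, form an irreducible variety of dimension $nj$. For some pair, $G$ is separable modulo $t$: let $T$ act on the cyclic summands of $Q$ by distinct constants. So the pairs with $G$ inseparable modulo $t$ have dimension at most $nj-1$.

Now fix $Q_1,\dots,Q_m$ of lengths $j_i$, with $\sum j_i\le D$. Consider the tuples $(b,x_i,I_i)$, where the $x_i\in\BA^1$ are distinct points over which $C_b$ is singular, and $I_i$ is an ideal of $C_b$ over $x_i$ with quotient of type $Q_i$. The jets of $P_b$ of order $j_i$ at the $x_i$ can be prescribed independently. So these tuples form a variety of dimension at most
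$$m+\sum(nj_i-1)+\Big(\dim B-\sum nj_i\Big)=\dim B.$$

Let $C_b$ have $\delta$-invariant $\delta_1\le\delta$. At a singular fiber $x$, let $R_x$ be the completed semi-local ring, $\tilde R_x$ its normalization, and $\delta_x=\dim\tilde R_x/R_x$. The ideals $zR_x$ with $z\in(t-x)^{\delta_x}\tilde R_x^\times$ have colength $n\delta_x$. They form a family of dimension $\dim\tilde R_x^\times/R_x^\times=\delta_x$. As $n\delta_1\le D$, one of the finitely many varieties above has a fiber of dimension at least $\delta_1$ over $b$. The lemma follows.
\end{proof}

The relative Hilbert schemes ${\rm Hilb}^j$ of our family are smooth. For $j\geq2g-1$ they are projective bundles over $J$. Smoothness descends from $j+1$ to $j$, because adding a disjoint smooth point is \'etale. With Lemma \ref{severi}, this verifies the hypotheses (A1)--(A4) of \cite[\S2]{MY}: the fibers are integral and planar, the Hilbert schemes are smooth, the codimension estimate holds, and there is a section through the smooth locus. We may therefore use the following result, which holds under these hypotheses in any characteristic; comp.\ also \cite{MS}.

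\begin{theorem}[{Ng\^o \cite{N}, Maulik--Yun \cite[Thms.~2.4, 2.13]{MY}}]\label{support}
The perverse cohomology sheaf of $Rf_*\BQ_\ell$ in degree $i+\dim B$ is the middle extension of the local system $\wedge^iH^1(C_b)$ from the locus of smooth curves. If $l_i$ is the alternating trace of Frobenius on the corresponding graded piece of $H^*(J_{b_0})$, then $\sum l_iu^i=L_C(u)$.
\end{theorem}

\section{A global intersection number}

Let $\CH$ be the scheme of pairs $(x,\CF'\subset\CF)$, where $x\in\BP^1$ and $\CF\in J$, and where $M'=\pr_*\CF'$ satisfies $M(-x)\subset M'\subset M$ with $M/M'$ locally free of rank $r$ over the base. On $\CH$ we put, in accordance with \eqref{colie},
$$\omega=\det(M/M')\otimes\det(M'/M(-x))^{-1}.$$
The variety of pairs consisting of a matrix and an invariant subspace of codimension $r$ is smooth of dimension $n^2$. So by Lemma \ref{smooth}, $\CH$ is smooth over $\BP^1$ of relative dimension $\dim J$. It is the zero scheme of a section of $\mathcal T\otimes\CO(D\infty)$ on the Grassmann bundle of $M_x$, where $\mathcal T$ is the relative tangent bundle. Hence over $x=0$ the $K$-theory class of $T_{\CH/\BP^1}$ is the pullback of $T_J$.

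Put $\CK=\omega_{C_b/\BP^1}(rc)$ and $\CF^D=\mathcal Hom(\CF,\CK)$. Over $\BA^1$ we have $\pr_*(\CF^D)=(\pr_*\CF)^\vee$. Define
$$p_1,p_2:\CH\to J,\qquad p_1=(\CF')^D,\quad p_2=\CF,$$
where $p_1$ is twisted by a line bundle on the base so as to be trivialized at $c$. The locus $\{p_1=\Fr\circ p_2\}$ lies over the finite set $B(k)$. Let $\CZ$ be its part over $b_0$. It is projective, and pulling back the graph of Frobenius gives a class $[\CZ]\in A_1(\CZ)$.

For a smooth curve $C_1$ with a separable map $\pr:C_1\to\BP^1$ of degree $n$, let $C_1^{[r]}={\rm Hilb}^r(C_1/\BP^1)$. This curve is finite flat of degree $\binom nr$ over $\BP^1$. Its points are divisors $\Phi$ of degree $r$ contained in a fiber $\pr^{-1}(x)$. For a family $\CG$ of line bundles on $C_1$ put
$$\omega(\CG,\Phi)=\det(\CG|_\Phi)^{2}\otimes\det(\CG|_{\pr^{-1}(x)})^{-1}.$$
If $C_b$ is smooth, then $\CH_b=J_b\times C_b^{[r]}$, $\CF'=\CF(-\Phi)$ and $\omega=\omega(\CF,\Phi)$. We use these formulas to define the analogue $\tilde\CZ$ of $\CZ$ for $\tilde C$. With $\tilde\CK=\omega_{\tilde C/\BP^1}(rc)$, it is given in $\Pic(\tilde C)\times\tilde C^{[r]}$ by
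\begin{equation}\label{lang}
\CG+\Fr(\CG)=\tilde\CK+\Phi.
\end{equation}
The isogeny $1+\Fr$ of the Jacobian is \'etale of degree
$$N=L_{\tilde C}(-1).$$
So $\tilde\CZ$ is finite \'etale of degree $N$ over $\tilde C^{[r]}$.

\begin{lemma}\label{eigen}
Let $C_1\to\BP^1$ be as above, over an algebraically closed field, with $C_1$ connected of genus $g_1$. Trivialize the Poincar\'e bundle $\CG$ at a point $c$, and identify the cohomology of every component of $\Pic(C_1)$ with $\wedge^*H^1(C_1)$. On $\Pic^{g_1-1+n+r}\times C_1^{[r]}$ consider the maps $m_1=\CG(-\Phi)$ and $m_2=\CG$. Then $\alpha\mapsto m_{1*}(c_1(\omega)\,m_2^*\alpha)$ acts on $\wedge^iH^1$ by the scalar
$$\kappa+2\beta(i-g_1),$$
where $\kappa$ depends only on $n$ and $r$. If $c_1(\omega)$ is replaced by the class of a fiber over $\BP^1$, the scalar is $\binom nr$.
\end{lemma}

\begin{proof}
The last assertion holds because translations act trivially on cohomology. For the first we may normalize $C_1^{[r]}$. We compute the Poincar\'e adjoint $U(\alpha)=m_{2*}(c_1(\omega)\,m_1^*\alpha)$.

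The K\"unneth component of $c_1(\omega)$ in $H^2(\Pic)\otimes H^0$ vanishes, because of the trivialization at $c$. Since $m_1^*$ is multiplicative, it follows that $U=w+\partial$. Here $w$ is the degree of $\omega$ on $\{\CG\}\times C_1^{[r]}$, and $\partial$ is the derivation of $\wedge^*H^1$ defined by the component in $H^1\otimes H^1$.

The discriminant of $C_1/\BP^1$ has degree $2(g_1-1+n)$. The norm to $\BP^1$ of the discriminant of the universal divisor $\Phi$ is its $\binom{n-2}{r-2}$-th power. Moreover $\Phi$ has degree $\binom{n-1}{r-1}$ over $C_1$. Therefore
$$\deg\det(\CG|_\Phi)=\binom{n-1}{r-1}(g_1-1+n+r)-\binom{n-2}{r-2}(g_1-1+n).$$
As $\deg\pr_*\CG=r$, we get $w=2\beta g_1+\kappa$, with $\kappa=2\beta(n-1)+2r\binom{n-1}{r-1}-r\binom nr$.

The factor $\det(\CG|_{\pr^{-1}(x)})$ does not contribute to $\partial$, because $H^1(\BP^1)=0$. The correspondence $\Phi$ between $C_1$ and $C_1^{[r]}$, composed with its transpose, sends $y\in C_1$ to
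$$\sum_{\Phi\ni y}\Phi=\beta\cdot y+\binom{n-2}{r-2}\pr^{-1}(\pr(y)).$$
So $\Phi$ multiplies the cup product pairing on $H^1$ by $\beta$. It follows that $\partial=2\beta\,\partial_1$, where $\partial_1$ is the derivation defined in the same way by the Poincar\'e bundle on $\Pic\times C_1$ and the map $(\CG,y)\mapsto\CG(-y)$.

The $H^1\otimes H^1$ component of the Poincar\'e bundle is the canonical tensor, so $\partial_1$ is a scalar on $H^1$. To find it, we evaluate on the top class, that is, on a fiber $\{(\CG'(y),y)\mid y\in C_1\}$. There the Poincar\'e bundle has degree
$$\deg\CG'+(2-2g_1)-1=\deg\CG-2g_1.$$
Here $2-2g_1$ is the self-intersection of the diagonal, and $-1$ comes from the trivialization at $c$. Hence $\partial_1=-1$ on $H^1$, and $U=w-2\beta j$ on $\wedge^jH^1$. Now take $j=2g_1-i$.
\end{proof}

\begin{theorem}\label{globalformula}
The class $[\CZ]$ has degree $\binom nrL_C(-1)$ over $\BP^1$, and
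$$\deg\big(c_1(\omega)\cap[\CZ]\big)=(\kappa-2\beta g)L_C(-1)-2\beta L_C'(-1).$$
The same formula holds for $\deg_{\tilde\CZ}\omega$, with $g-\delta$ and $L_{\tilde C}$ in place of $g$ and $L_C$.
\end{theorem}

\begin{proof}
We use the Lefschetz formula of \cite[Prop.~A.12]{YZ}. It applies to a cycle $z$ of dimension $\dim J$ on a proper correspondence over $B$ of the smooth variety $J$, with $J$ proper over $B$. It says that the intersection number of $z$ with the graph of Frobenius over $b_0$ is the alternating trace of $p_{1*}(z\cap p_2^*)\circ{\rm Frob}$ on $H^*(J_{b_0})$.

Take $z=c_1(\omega)\cap[\CH]$. It defines an endomorphism of $Rf_*\BQ_\ell$. Over the locus of smooth curves, duality acts on $\wedge^iH^1$ by $(-1)^i$. So by Lemma \ref{eigen} our endomorphism is $(-1)^i(\kappa+2\beta(i-g))$ there. By Theorem \ref{support} it is the same scalar on the whole perverse cohomology sheaf. The trace is therefore $\sum(-1)^i(\kappa+2\beta(i-g))\,l_i$, as claimed.

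The degree over $\BP^1$ is obtained in the same way from the class of a fiber. For $\tilde C$ we apply the argument with $B$ a point. The intersection with the graph of Frobenius is then generically transversal, so it is the fundamental class of $\tilde\CZ$.
\end{proof}

\section{Proof of Theorem \ref{main} (i)}\label{proof1}

We now work over $\BF$, and identify the completion of $\BP^1$ at $x=0$ with $\Spf\,\Ob$.

\begin{lemma}\label{generic}
The scheme $\CZ$ is finite over $\BP^1\setminus\{0\}$ and generically \'etale. Over each geometric generic point $\Phi$ of $\tilde C^{[r]}$ it has exactly $L_C(-1)$ points.
\end{lemma}

\begin{proof}
For $x\ne0$ the sheaf $\CF$ is invertible near $\pr^{-1}(x)$. So $\CF'=\CF(-\Phi)$ for one of finitely many $\Phi$. For fixed $\Phi$ we are equating an automorphism of $J_{b_0}$ with Frobenius, and there are finitely many solutions. Where the spectral curve is \'etale over $x$, the map $(p_1,x):\CH\to J\times\BP^1$ is \'etale. Since $d\Fr=0$, $\CZ$ is \'etale over $\BP^1$ there.

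Given generic $\Phi_1$ and $\Phi_2$, Lang's theorem gives a point $\mathcal A$ of $\Pic^0(C)$ with $\mathcal A+\Fr(\mathcal A)=\Phi_2-\Phi_1$. Tensoring with $\mathcal A$ identifies the two fibers. Their common cardinality follows from Theorem \ref{globalformula}.
\end{proof}

\begin{proposition}\label{unif}
The completion of $\CZ$ along $x=0$ is the disjoint union of $N$ copies of $\coprod_{\gamma\in\Sigma(P)}Z(\gamma)$. Under this isomorphism $M'\subset M$, completed at $t=0$, becomes the pair $M^*\subset M$ of \eqref{lattices}.
\end{proposition}

\begin{proof}
Trivialize $\CK$ at $c$ over $k$. A point of $\CZ$ near $x=0$ comes with a unique isomorphism $\tau:(\sigma^*\CF)^D\to\CF'$ respecting the trivializations at $c$. On the complement $C^\circ$ of the fiber $t=0$, it is an isomorphism onto $\CF$ when $x$ is nilpotent. On the punctured completion at $t=0$ it defines a sesquilinear form, for which $M'=M^*$.

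For $\gamma\in\Sigma(P)$ choose an $\Ob_K$-lattice $L_\gamma\subset\breve V$. Write $L_\gamma^*=L_\gamma(-\Phi_\gamma)$, with a divisor $\Phi_\gamma$ on $\tilde C$ over $t=0$. Its degree is $\equiv r\bmod2$, so equation \eqref{lang} with $\Phi=\Phi_\gamma$ has exactly $N$ solutions $\CG\in\Pic(\tilde C)(\BF)$. Each $\CG|_{C^\circ}$ carries a normalized $\tau$. By Lemma \ref{forms} (iii) we may fix, for each $\CG$, an isometry between its completion at $t=0$ and $L_\gamma$. Gluing a point $M$ of $Z(\gamma)(S)$ to the constant family $\CG|_{C^\circ}$ gives an $S$-point of $\CZ$. This defines the morphism.

It is bijective on $\BF$-points. Indeed, a point $\CF$ of the special fiber defines a $K$-form. By Lemma \ref{forms} (i), and since $M/M^*$ has length $r$, this form is isometric to $(\breve V,\gamma)$ for a unique $\gamma\in\Sigma(P)$. By Lemma \ref{forms} (ii), the preimage of $L_\gamma$ does not depend on the isometry. Gluing it to $\CF|_{C^\circ}$ recovers $\CG$. As $\CG$ has no automorphisms preserving its trivialization, we also recover $M$.

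The morphism induces isomorphisms of complete local rings. Indeed, over an artinian base, iterating $\tau$ identifies $(\CF|_{C^\circ},\tau)$ with the constant family in a unique way. Finally, $Z(\gamma)_{\rm red}$ is closed in a bounded part of the affine Grassmannian by Lemma \ref{bounded}, hence is projective. So the map of reduced schemes is proper, unramified and bijective, hence an isomorphism. The proposition follows.
\end{proof}

Condition (F) follows from Lemma \ref{generic} and Proposition \ref{unif}. The first identity of Conjecture \ref{AFL} follows from Theorem \ref{globalformula} and \eqref{euler}.

Let $S$ run through the normalizations of the components of $\CZ$ which dominate $\BP^1$. By Lemma \ref{generic},
\begin{equation}\label{decomp}
[\CZ]=\sum_S[S]+[\CZ]^{\rm v},
\end{equation}
with a class $[\CZ]^{\rm v}$ on the fiber $x=0$. It is determined by the restriction of $[\CZ]$ to the complement $\CZ^\circ$ of the horizontal components.

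\begin{lemma}\label{vertical}
$\deg\big(c_1(\omega)\cap[\CZ]^{\rm v}\big)=N\sum_\gamma\deg\big(c_1(\omega)\cap[Z(\gamma)]^{\rm v}\big)$.
\end{lemma}

\begin{proof}
By definition, $[\CZ]^{\rm v}=\{c(p_1^*T_J)\cap s(\CZ^\circ,\CH)\}_1$. By Proposition \ref{unif} and Lemma \ref{ambient}, the classes $[Z(\gamma)]^{\rm v}$ on all the copies add up to $\{c(T_{\CH/\BP^1})\cap s(\CZ^\circ,\CH)\}_1$. On this fiber $c(T_{\CH/\BP^1})=c(p_2^*T_J)$. By Lemma \ref{smooth} (ii), neither total Chern class affects degrees.
\end{proof}

\begin{lemma}\label{horizontal}
$\sum_S\deg_S\omega=L_R(-1)\deg_{\tilde\CZ}\omega+N\sum_\gamma\sum_xh(X_x)$.
\end{lemma}

\begin{proof}
Fix $S$, and consider $M'\subset M$ on $\BP^1\times S$. Let $M^\flat\subset M\subset M^\sharp$ be the largest reflexive $\pr_*\CO_{\tilde C}$-module contained in $M$ and the smallest one containing $M$. They come from line bundles $\CF^\flat$ and $\CF^\sharp$ on the smooth surface $\tilde C\times S$. These agree with $\CF$ away from $t=0$, so they are trivialized at $c$. At the generic point of the divisor $t=0$ we have $M'=M$. Hence $\CF'^\flat=\CF^\flat(-\Phi)$ and $\CF'^\sharp=\CF^\sharp(-\Phi)$ for one and the same $\Phi\in\tilde C^{[r]}(S)$. Put
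$$w(S)=\tfrac12\big(\deg\omega(\CF^\sharp,\Phi)+\deg\omega(\CF^\flat,\Phi)\big).$$

\smallskip
\noindent\emph{Step 1.} The operations $\flat$ and $\sharp$ commute with the flat pullback $\sigma^*$, and duality interchanges them. So in the group of morphisms $S\to\Pic(\tilde C)$ we have
$$\CF^\sharp+\Fr(\CF^\flat)=\tilde\CK+\Phi=\CF^\flat+\Fr(\CF^\sharp).$$
Let $\CG$ be a solution of \eqref{lang} over a finite cover of $S$. Then $\CF^\sharp+\CF^\flat-2\CG$ is killed by $1+\Fr$, hence is torsion. The degree of $\omega(\CG,\Phi)$ is an affine linear function of $\CG$, by the multiplicativity of norms. Therefore $w(S)/\deg(S/\BP^1)$ is the degree of $\omega$ on any component of $\tilde\CZ$ lying over the same component of $\tilde C^{[r]}$, divided by the degree of that component over $\BP^1$. By Lemma \ref{generic} and \eqref{euler},
$$\sum_Sw(S)=\frac{L_C(-1)}N\deg_{\tilde\CZ}\omega=L_R(-1)\deg_{\tilde\CZ}\omega.$$

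\smallskip
\noindent\emph{Step 2.} Let $y\in S$ lie over $x=0$, with ramification index $e_y$. Normalize valuations at $y$ by $v(\zeta)=1$. The inclusion $M\subset M^\sharp$ induces maps on $M/M'$ and on $M'/\xi M$. Let $a^\sharp$ and $b^\sharp$ be the valuations of their determinants. Define $a^\flat$ and $b^\flat$ in the same way from $M^\flat\subset M$. These maps are isomorphisms away from $x=0$, so
\begin{equation}\label{difference}
\deg_S\omega-w(S)=\sum_ye_y\cdot\tfrac12\big(a^\flat-b^\flat-a^\sharp+b^\sharp\big).
\end{equation}
The determinant of $M\subset M^\sharp$ is a power of $t$ times a unit. Setting $t=\zeta$ shows that the exponent is $a^\sharp+b^\sharp$. The same holds for $\flat$.

The local shtuka of $X_y$ is $M\oplus M^\vee$. Its reflexive $\CO_K$-span $M^\sharp\oplus(M^\flat)^\vee$ is again a local shtuka with cokernel killed by $\xi$, as one checks at the primes of height one. It defines an isogeny $\psi$ to $X_y$ from a module with $\CO_K$-action. The height of $\psi$ is $a^\sharp+b^\sharp+a^\flat+b^\flat$, and $v(\det\Lie\,\psi)=a^\sharp+b^\flat$ by \eqref{colie}. Using $\psi^{-1}$ in \eqref{height}, we get
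$$h(X_y)=\tfrac12\big(a^\flat-b^\flat-a^\sharp+b^\sharp\big).$$
The point $y$ accounts for $e_y$ geometric points of the generic fiber. Summing \eqref{difference} over $S$ and using Proposition \ref{unif} proves the lemma.
\end{proof}

We now combine \eqref{decomp} with Lemmas \ref{vertical} and \ref{horizontal}, and then insert Theorem \ref{globalformula} and \eqref{euler}. This gives
\begin{align*}
\frac N{\log q}\sum_\gamma\Int(\gamma)&=\deg\big(c_1(\omega)\cap[\CZ]\big)-L_R(-1)\deg_{\tilde\CZ}\omega\\
&=-2\beta N\big(\delta L_R(-1)+L_R'(-1)\big).
\end{align*}
By \eqref{orb}, $O'(P,0)=\log q\,(\delta L_R(-1)+L_R'(-1))$. This proves Theorem \ref{main} (i). \qed

\section{Comparison of close fields}

From now on $F$ is $p$-adic of ramification index $e$, and a prime marks objects attached to $F'=k((t))$. We identify $\CO/\pi^e$ with $k[t]/t^e$, sending $\pi$ to $t$. This identification extends to $\CO_E$ and $\Ob$. It also extends to $\End(Y_\BF)=\CO_E[\Pi]$, where $\Pi(x)=x^q$ and $\Pi^2=\pi$, and hence to $\End(\BX_\BF)$ with its Rosati involution. So we may speak of congruences between objects over $F$ and over $F'$.

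\begin{lemma}\label{orders}
Let $A$ and $A'$ be finite flat algebras over $\CO$ and $\CO'$ (or $\Ob$ and $\Ob'$) with $A/\pi^\nu\simeq A'/t^\nu$. Suppose that the discriminant of $A'$ has valuation $\Delta$, where $2\Delta<\nu\le e$. Then the same holds for $A$, and the normalizations are compatibly isomorphic modulo $\pi^{\nu-2\Delta}$.
\end{lemma}

\begin{proof}
The discriminants are congruent. Every order containing $A$ is of the form $\pi^{-\Delta}I$ for a lattice $\pi^\Delta A\subset I\subset A$. Such an $I$ gives an order if and only if $I\cdot I\subset\pi^\Delta I$, which can be tested modulo $\pi^{2\Delta}$. So the orders on the two sides correspond, and so do the maximal ones. The product $xy/\pi^\Delta$ on $I/\pi^{\nu-2\Delta}I$ is determined by $A/\pi^\nu$.
\end{proof}

An index $\nu$ will denote reduction modulo $\pi^\nu$. Let $\CN(a)\subset\CN_\nu$ be the closed locus where $\pi^a\rho^{-1}$ is an isogeny. Along an ideal of square zero killed by $\pi$, the product of any homomorphism with $\pi$ lifts. So if $I_a$ is the ideal of $\CN(a)$, then
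\begin{equation}\label{thick}
I_{a+1}\subset I_a^2+\pi I_a.
\end{equation}

\begin{proposition}\label{close}
Given $\nu,a,m,c$, there is a $\mu$ with the following property. For $e\ge\mu$ there is an isomorphism $\CN(a)\simeq\CN'(a)$ over $\Ob/\pi^\nu$. It respects the subschemes $\CN(a_1)$ for $a_1\le a$, and it comes with an isomorphism $X[\pi^m]\simeq X'[t^m]$. If $\pi^c\gamma$ and $t^c\gamma'$ are endomorphisms of $\BX_\BF$ and $\BX'_\BF$ congruent modulo $\pi^\mu$, it identifies the loci where $\gamma$ and $\gamma'$ lift, and over these loci their actions on $X[\pi^m]$.
\end{proposition}

\begin{proof}
\emph{Step 1.} Fix a large $j$. We claim that for large $e$ the finite $\CO_E/\pi^j$-modules $\BX[\pi^j]$ and $\BX'[t^j]$ over $\Ob/\pi^\nu$ are isomorphic, compatibly with the Weil pairings and an isomorphism $\BL[\pi^j]\simeq\BL'[t^j]$.

In Lubin--Tate theory, the terms of degree $i$ of the group law and of the endomorphisms are obtained from the lower terms by a universal formula, with one division by $\pi-\pi^i$. So they are congruent for $F$ and $F'$ modulo $\pi^{e-i}$. The coordinate on $Y[\pi^j]$ and on $\BL[\pi^j]$ over $\Ob/\pi^\nu$ is nilpotent of bounded order. This gives the isomorphisms of groups.

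It remains to compare two alternating $\CO'$-bilinear pairings $Y'[t^j]^2\to\BL'[t^j]$. On coordinate modules, such a pairing is a Frobenius-equivariant map
$$M(\BL')/t^j\to\wedge^2\big(M(Y')/t^j\big)$$
between free modules of rank one over the local ring $(\Ob/\pi^\nu)[t]/t^j$. Both our pairings are non-degenerate over $\BF$, so both maps are isomorphisms. Hence they differ by an automorphism of $\BL'[t^j]$.

\smallskip
\noindent\emph{Step 2.} Over either field, a point of $\CN(a)$ is determined by the kernel $H$ of $\alpha=\pi^a\rho^{-1}$. This is an $\CO_E$-stable finite locally free subgroup of $\BX[\pi^{2a}]$ of order $q^{2an}$. Conversely, given such an $H$, put $X=\BX/H$, so that $X[\pi^m]=\pi^{-m}H/H$.

Strictness and the signature condition can be tested on the module of invariant differentials of $X[\pi^{\nu+1}]$, which is $(\Lie X)^\vee/\iota(\pi)^{\nu+1}$. Indeed, if the action on this quotient is strict, then $\iota(\pi)^\nu$ kills it. As $\iota(\pi)$ is nilpotent, $\iota(\pi)^\nu$ then kills $(\Lie X)^\vee$.

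Let $\alpha_1:X\to\BX$ satisfy $\alpha_1\alpha=\pi^{2a}$. The quasi-polarization $\lambda$ on $X$ is defined by $\lambda\alpha=\alpha_1^\vee\lambda_\BX$, and has height zero. It is therefore principal if and only if $\alpha_1^\vee\lambda_\BX$ kills $H$. Since $H=\alpha_1(X[\pi^{2a}])$, this means that $H$ is totally isotropic in $\BX[\pi^{2a}]$.

Thus $\CN(a)$ and $X[\pi^m]$ depend only on the data of Step 1. So does $\CN(a_1)$, which is defined by $\BX[\pi^{a-a_1}]\subset H$.

\smallskip
\noindent\emph{Step 3.} The endomorphism $\gamma_1=\pi^{\nu+c}\gamma$ lifts to $\BX$ over $\Ob/\pi^\nu$. Its value on a point is obtained by reducing modulo $\pi$, applying $\pi^c\gamma$, lifting arbitrarily, and multiplying by $\pi^\nu$. So its action on $\BX[\pi^{j-\nu}]$ depends only on $\BX[\pi^j]$ and on $\pi^c\gamma$ modulo $\pi^j$. Now $\gamma$ lifts to $X$ if and only if $\gamma_1(\pi^{-\nu-c}H)\subset H$, and its action on $X[\pi^m]$ is then determined by $\gamma_1$.
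\end{proof}

\section{Proof of Theorem \ref{main} (ii)}\label{proof2}

The monic polynomials $P'\in\CO'[T]$ of degree $n$ with $v({\rm disc}\,P')\le\Delta$ form a compact set. It therefore suffices to fix $P'$, and to find $\mu$ such that Conjecture \ref{AFL} holds for all $F$ with $e\ge\mu$ and all elliptic $P$ congruent to $P'$ modulo $\pi^\mu$. All constants below depend only on $P'$. We first choose $\nu$ large in terms of these constants, and then $\mu$ large in terms of $\nu$.

\smallskip
\noindent\emph{Step 1: the analytic side and the orbits.} By Lemma \ref{orders}, the inclusions $R\subset\CO_K$ and $R'\subset\CO_{K'}$ are congruent to high order. So $P'$ is elliptic, with the same $\delta$ and the same $f_i$. The polynomial $L_R$ is determined by the $f_i$ and the numbers of ideals of colength at most $2\delta$. Hence $O(P,s)=O(P',s)$.

Fix representatives $\gamma'$ of $\Sigma(P')$. For each, choose a self-adjoint $\gamma_1\in\End_E(V)$ congruent to it. Its characteristic polynomial is close to $P$, so by Hensel's lemma $\CO[\gamma_1]$ has a generator $\gamma$ close to $\gamma_1$ with characteristic polynomial $P$. The projectors onto the $K_i$-components of $V$ and $V'$ are congruent, so the discriminants of these components have the same parities. By Lemma \ref{forms} (i), the elements $\gamma$ represent $\Sigma(P)$.

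Put $Z=Z(\gamma)$ and $Z'=Z(\gamma')$. By Theorem \ref{main} (i), it remains to show that $Z$ satisfies (F), that $\deg Z=\deg Z'$, and that $\Int(\gamma)=\Int(\gamma')$.

\smallskip
\noindent\emph{Step 2: infinitesimal neighborhoods.} The scheme $Z'_\nu$ is of finite type, so it lies in some $\CN'(a)$. By Lemma \ref{bounded} we can choose $a$, independently of $F$, so that also $Z_{\rm red}\subset\CN(a)$. Proposition \ref{close} gives $Z\cap\CN(a)=Z\cap\CN(a+1)$. By \eqref{thick} and Nakayama's lemma, $Z_\nu\subset\CN(a)$. Hence
$$Z_\nu\simeq Z'_\nu.$$
In particular $Z$ is $\pi$-adic and proper. By \eqref{thick} again, the $j$-th infinitesimal neighborhood of $Z_\nu$ in $\CN_\nu$ lies in $\CN(a+j+\nu)$. So the isomorphism extends to these neighborhoods, for any $j$ fixed in advance. It respects $\omega$, which is determined by $X[\pi^\nu]$.

\smallskip
\noindent\emph{Step 3: the horizontal part.} Let $t^{c_1}$, with $c_1\geq 1$, kill the torsion of $\CO_{Z'}$, and let $Z'^{\rm h}=\Spf\,A'$. The sheaf $\CO_Z/{\rm Ann}(\pi^{c_1})$ is isomorphic to $\pi^{c_1}\CO_Z$. By Step 2 it is congruent to $A'$ modulo $\pi^{\nu-c_1}$. So it is a finite $\Ob$-algebra $A$, generated as a module by ${\rm rk}\,A'$ elements.

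Write the normalization of $A'$ as $\prod\CO'_y$. Lifting Eisenstein polynomials gives discrete valuation rings $\CO_y$ over $\Ob$ with $\CO_y/\pi^\nu\simeq\CO'_y/t^\nu$, and hence points of $Z(\CO_y/\pi^\nu)$. Near such a point, $Z$ is given by $d$ equations in $d$ variables. Their Jacobian determinant generates the Fitting ideal of $\Omega_{Z/\Ob}$. So its valuation is the same as for $Z'$, and is at most a constant $c_2$ because $Z'$ is generically \'etale. By Hensel's lemma, our point is congruent modulo $\pi^{\nu-c_2}$ to a point of $Z(\CO_y)$.

The resulting map $A\to\prod\CO_y$ is congruent to $A'\to\prod\CO_y'$ to high order. By Nakayama's lemma its cokernel is torsion. Counting generators, we see that $A$ is free of rank ${\rm rk}\,A'$, with normalization $\prod\CO_y$. Hence $Z^{\rm h}=\Spf\,A$, condition (F) holds, and $\deg Z=\deg Z'$. Moreover $Z^\circ$ is killed by $\pi^{c_1}$ and is identified with $Z'^\circ$.

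\smallskip
\noindent\emph{Step 4: the heights.} For each $y$, the groups $G=X_y[\pi^\delta]$ and $G'=X'_y[t^\delta]$ are congruent modulo $\pi^{\nu-c_2}$, compatibly with the actions of $R/\pi^\delta=R'/t^\delta$. By Lemma \ref{orders}, the normalizations of their affine algebras are congruent to high order. In particular the points of their generic fibers correspond.

A non-zero torsion point of a formal $\CO$-module is never $\equiv0$ modulo $\pi^2$. Indeed, on non-zero points $\equiv0$ modulo $\pi^2$, the map $[\pi]$ raises the least valuation of the coordinates by exactly one. So the condition of being killed by $\pi^\delta\CO_K$ can be tested modulo $\pi^2$, and the subgroups $H$ and $H'$ of \S\ref{intersection} have corresponding points.

The affine algebra of $H$ is the image of that of $G$ in the corresponding factors of the normalization. For large $\nu$ it therefore has the same rank and the same valuation of the discriminant over $\CO_y$ as that of $H'$. The different of $H$ is generated by $\det\Lie\,\varphi$, so $v(\det\Lie\,\varphi)=v({\rm disc}\,H)/|H|$. Hence $h(X_y)=h(X'_y)$.

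\smallskip
\noindent\emph{Step 5: the vertical class.} Let $\mathcal C$ and $\mathcal C'$ be the normal cones of $Z^\circ=Z'^\circ$ in $\CN$ and in $\CN'$. Choose $j\ge1$ such that $\mathcal C'$ is defined by relations of degree at most $j$ in the symmetric algebra of the conormal sheaf. For $\nu\ge c_1(j+1)$, the $j$-th infinitesimal neighborhood of $Z^\circ$ in $\CN$ lies in $\CN_\nu$. So Step 2 identifies the two tangent bundles on $Z^\circ$, and gives a closed immersion $\mathcal C\subset\mathcal C'$.

We show that $\mathcal C$ and $\mathcal C'$ have the same fundamental cycle. Choose one closed point $z$ in the image of each irreducible component of $\mathcal C'$. It suffices to prove equality over $\widehat\CO_{Z,z}$ for these finitely many $z$. A surjective endomorphism of a noetherian ring is bijective, so it even suffices to show that the two graded rings are abstractly isomorphic there.

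Choose coordinates at $z$ which agree on the infinitesimal neighborhoods, and put $\mathfrak A=W(\BF)[[t,x_1,\dots,x_d]]$. Then
$$\widehat\CO_{\CN',z}=\mathfrak A/(p),\qquad\widehat\CO_{\CN,z}=\mathfrak A/(p-t^e\epsilon),$$
with a unit $\epsilon$. The ideals of $Z$ and $Z'$ have the same preimage $\mathfrak J\subset\mathfrak A$. It contains $t^{c_1}$ and does not depend on $F$. By Artin--Rees there is a $c_3$ with $(p)\cap\mathfrak J^{i+c_3}\subset p\,\mathfrak J^i$ for all $i$.

Let $e\ge c_1(c_3+1)$ and $f\in\mathfrak J^i\setminus\mathfrak J^{i+1}$. Then $pf\notin\mathfrak J^{i+c_3+1}$, whereas $t^e\epsilon f\in\mathfrak J^{i+c_3+1}$. So $pf$ and $(p-t^e\epsilon)f$ have the same initial form. Hence the two principal ideals have the same initial ideal in ${\rm gr}_{\mathfrak J}\mathfrak A$, and the graded rings are isomorphic.

It follows that $s(Z^\circ,\CN)=s(Z'^\circ,\CN')$, and so $[Z]^{\rm v}=[Z']^{\rm v}$. Together with Steps 2 and 4 this gives $\Int(\gamma)=\Int(\gamma')$. Theorem \ref{main} (ii) is proved. \qed

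\begin{thebibliography}{CLZ}

\bibitem[AH]{AH} E.~Arasteh Rad, U.~Hartl, \emph{Local $\mathbb P$-shtukas and their relation to global $\mathfrak G$-shtukas}, M\"unster J. Math. {\bf 7} (2014).

\bibitem[BI]{BI} S.~Bartling, K.~Ito, \emph{Close fields, affine Springer fibers and fundamental lemmas}, arXiv:2603.18574.

\bibitem[BNR]{BNR} A.~Beauville, M.~S.~Narasimhan, S.~Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. reine angew. Math. {\bf 398} (1989).

\bibitem[C]{C} R.~Chen, \emph{Co-rank 1 arithmetic Siegel--Weil I--IV}, preprints, 2024.

\bibitem[CLZ]{CLZ} R.~Chen, W.~Lu, W.~Zhang, \emph{Faltings heights and subleading terms of adjoint $L$-functions}, work in progress; lecture of R.~Chen, Cambridge (Mass.), August 2026.

\bibitem[D]{D} P.~Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.

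\bibitem[Fa]{Fa} G.~Faltings, \emph{Group schemes with strict $\CO$-action}, Mosc. Math. J. {\bf 2} (2002).

\bibitem[Fu]{Fu} W.~Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[HS]{HS} U.~Hartl, R.~K.~Singh, \emph{Local shtukas and divisible local Anderson modules}, Canad. J. Math. {\bf 71} (2019).

\bibitem[MY]{MY} D.~Maulik, Z.~Yun, \emph{Macdonald formula for curves with planar singularities}, J. reine angew. Math. {\bf 694} (2014); numbering as in arXiv:1107.2175.

\bibitem[MS]{MS} L.~Migliorini, V.~Shende, \emph{A support theorem for Hilbert schemes of planar curves}, J. Eur. Math. Soc. {\bf 15} (2013).

\bibitem[M]{M} A.~Mihatsch, \emph{Relative unitary RZ-spaces and the arithmetic fundamental lemma}, J. Inst. Math. Jussieu {\bf 21} (2022).

\bibitem[MZ]{MZ} A.~Mihatsch, W.~Zhang, \emph{On the arithmetic fundamental lemma conjecture over a general $p$-adic field}, J. Eur. Math. Soc. {\bf 26} (2024).

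\bibitem[NT]{NT} Y.~Nakkajima, Y.~Taguchi, \emph{A generalization of the Chowla--Selberg formula}, J. reine angew. Math. {\bf 419} (1991).

\bibitem[N]{N} B.~C.~Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES {\bf 111} (2010).

\bibitem[RTZ]{RTZ} M.~Rapoport, U.~Terstiege, W.~Zhang, \emph{On the arithmetic fundamental lemma in the minuscule case}, Compos. Math. {\bf 149} (2013).

\bibitem[W]{W} Z.~Wang, \emph{Diagonal cycles on Shtukas and the adjoint $L$-function}, arXiv:2607.25237.

\bibitem[Y1]{Y1} Z.~Yun, \emph{The fundamental lemma of Jacquet and Rallis}, with an appendix by J.~Gordon, Duke Math. J. {\bf 156} (2011).

\bibitem[Y2]{Y2} Z.~Yun, \emph{Orbital integrals and Dedekind zeta functions}, arXiv:1303.2420.

\bibitem[YZ]{YZ} Z.~Yun, W.~Zhang, \emph{Shtukas and the Taylor expansion of $L$-functions}, Ann. of Math. {\bf 186} (2017).

\bibitem[Z1]{Z1} W.~Zhang, \emph{On arithmetic fundamental lemmas}, Invent. Math. {\bf 188} (2012).

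\bibitem[Z2]{Z2} W.~Zhang, \emph{Weil representation and arithmetic fundamental lemma}, Ann. of Math. {\bf 193} (2021).

\bibitem[ZZ]{ZZ} Z.~Zhang, \emph{Maximal parahoric arithmetic transfers, resolutions and modularity}, Duke Math. J. {\bf 174} (2025).

\end{thebibliography}

\end{document}
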